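# The Sierpiński exponent in Weyl's law for every polygon, and a power saving for every polyhedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every polygon, rational or not, the remainder in the two-term Weyl law is $O(\lambda^{2/3}\log^{5/3}\lambda)$. For every flat polyhedron of dimension $d\ge2$ it is $O(\lambda^{d-4/3}\log^{5/3}\lambda)$. The Riesz means of every polygon have three-term asymptotics, including the corner term, for all orders $\gamma>1/2$, and this range is optimal. The proof makes Wunsch's non-constructive approach to the Poisson relation quantitative for times up to about $\lambda^{1/3}$.

## 1. Introduction

A *flat polyhedron* $X$ of dimension $d\ge2$ is a finite family of Euclidean $d$-simplices in which some disjoint pairs of facets, belonging to different simplices, are glued by isometries. The unglued facets form $\partial X$. Examples are polygons, polyhedral domains in $\mathbb R^d$ (convex or not), translation surfaces, and all compact flat surfaces with cone points.

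The Neumann Laplacian ($\kappa=+1$) is defined by the form $\int|\nabla u|^2$ on functions that are $H^1$ on each simplex and have matching traces on glued facets. For the Dirichlet Laplacian ($\kappa=-1$) we also require zero trace on $\partial X$. Write $\lambda_j^2$ for the eigenvalues and $\omega_n$ for the volume of the unit ball in $\mathbb R^n$. Put
$$N(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad W(\lambda)=\frac{\omega_d|X|}{(2\pi)^d}\lambda^d+\frac\kappa4\,\frac{\omega_{d-1}|\partial X|}{(2\pi)^{d-1}}\lambda^{d-1}.$$

### Previous results

For polygons and polyhedral domains, Fedosov [Fe] proved $N-W=O(\lambda^{d-1})$. Ivrii's two-term law [Iv1] was extended to piecewise smooth boundaries by Vassiliev [Va]; see also [Iv2]. This gives $o(\lambda^{d-1})$.

Under quantitative hypotheses on the flow, the long-time methods of Volovoy [Vo] and Ivrii [Iv3] give $O(\lambda^{d-1-\delta})$ for some small $\delta>0$. I recall polyhedral billiards being discussed in [Iv3], so I claim no priority for the mere existence of some $\delta$. To my knowledge, explicit exponents for polygons were known only when the spectrum reduces to counting lattice points, as for rectangles and three special triangles. There Sierpiński's classical bound for the circle problem is $O(\lambda^{2/3})$, and exponential sums improve it slightly.

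For a general polygon, Frank and Larson [FL, Theorems 6.2 and 6.3] expanded the Riesz mean $\sum(\lambda^2-\lambda_j^2)_+^\gamma$ with remainder $O(\lambda^{\gamma+1})$. This detects the corner term when $\gamma>1$. Criner, Mårdby and Shapiro [CMS] obtained a full expansion for the integrable polygons, with a fourth term of order $\lambda^{\gamma+1/2}$, and conjectured such an expansion for all polygons. For $\gamma=1$, a conjecture of this kind goes back to Strichartz [St].

### New results

**Theorem A.** For every flat polyhedron and either boundary condition,
$$N(\lambda)=W(\lambda)+O\big(\lambda^{d-4/3}\log^{5/3}\lambda\big).$$

No rationality, Diophantine or dynamical hypothesis is needed.

**Theorem B.** Let $d=2$ and $\gamma>0$. Then
$$\sum_j(\lambda^2-\lambda_j^2)_+^\gamma=\frac{|X|\lambda^{2\gamma+2}}{4\pi(\gamma+1)}+\frac{\kappa|\partial X|\,\Gamma(\gamma+1)}{8\sqrt\pi\,\Gamma(\gamma+\frac32)}\lambda^{2\gamma+1}+C_X\lambda^{2\gamma}+\mathcal R_\gamma(\lambda),$$
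where
$$\mathcal R_\gamma(\lambda)=\begin{cases}O(\lambda^{\gamma+1/2}\log^{5/2}\lambda),&\gamma>1/2,\\ O(\lambda^{2(\gamma+1)/3}\log^{7/2}\lambda),&0<\gamma\le1/2.\end{cases}$$
Here $C_X$ is the constant term of the heat trace.

For a polygon with angles $\alpha_i$, it is known that $C_X=\sum(\pi^2-\alpha_i^2)/(24\pi\alpha_i)$; see [FL].

Thus $\mathcal R_\gamma=o(\lambda^{2\gamma})$ for all $\gamma>1/2$. Both this range and the exponent $\gamma+1/2$ are optimal. Indeed, for a rectangle $\mathcal R_\gamma=F(\lambda)\lambda^{\gamma+1/2}+O(\lambda^\gamma)$, where $F$ is a nonzero almost periodic function if $\gamma>1/2$ and is unbounded if $\gamma\le1/2$ [CMS].

The case $\gamma=1$ shows that Strichartz's averaged error at energy $E$ is $O(E^{-1/4}\log^{5/2}E)$ on these surfaces. This is his conjectured order up to the logarithm. I do not prove the full expansions conjectured in [St, CMS].

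Both theorems rest on one estimate. Fix a real even Schwartz function $\eta$ with $\hat\eta\in C_c^\infty(-1,1)$ and $\hat\eta=1$ on $[-\frac12,\frac12]$. Put
$$\eta_T(\mu)=T\eta(T\mu),\qquad g_\infty=1_{[-\lambda,\lambda]},\qquad g_T=g_\infty*\eta_T,$$
$$L=\log\lambda,\qquad T_*=\lambda^{1/3}L^{-5/3}.$$

**Theorem C.** Uniformly for $1\le T\le T_*$,
$$\sum_jg_T(\lambda_j)=\frac1\pi\int\frac{\sin\lambda t}{t}\,\hat\eta(t/T)\sum_j\cos(t\lambda_j)\,dt=W(\lambda)+O\big(\lambda^{d-3/2}T^{1/2}L^{5/2}\big).$$

### Method

Wunsch [Wu] estimates the wave trace of a conic manifold without constructing the propagator. He inserts a microlocal partition of unity, with purely spatial cutoffs at the singular set. He then treats each piece according to whether its geodesics diffract or close up.

We do the same at a scale $r\approx(T/\lambda)^{1/2}$. Each piece is followed until the first time $\tau$ at which it approaches an edge or returns to itself. It then contributes an error $O(\lambda^{d-1}/\tau)$. In place of the smoothing property of diffraction used in [Wu], we show that the pieces with $\tau\approx S$ have measure $O(SrL)$.

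For the returning pieces this requires no count of periodic orbits. A returning geodesic has almost the same distance to the edges on two far-apart time intervals, and a semiconcavity argument shows that this coincidence is rare.

Tauberian arguments with a position-dependent time go back to Seeley [Se]. Decompositions into beams were used for Weyl remainders by Canzani and Galkowski [CG]. Long-time wave packets avoiding cone points appear in [FU].

Throughout, $\lambda$ is large. Implied constants may depend on $X$, $\eta$ and $\gamma$, but not on $\lambda$ or $T$.

## 2. The double and its local models

Let $M$ consist of two copies of $X$ glued along $\partial X$, and let $R$ exchange the copies. Let $\Sigma$ be the union of the $(d-2)$-faces of the simplices. Then $M^\circ=M\setminus\Sigma$ is a smooth flat manifold. Put
$$\rho=\operatorname{dist}(\cdot,\Sigma),\qquad b=\operatorname{dist}(\cdot,\partial X)\in[0,\infty].$$
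Note that $\operatorname{dist}(x,Rx)=2b(x)$ and $\rho\circ R=\rho$.

**Local geometry.** For distinct facets $F,F'$ of a simplex $Q$ and $x\in Q$, barycentric coordinates give
$$\operatorname{dist}(x,F\cap F')\lesssim \operatorname{dist}(x,F)+\operatorname{dist}(x,F').$$
Let $\rho_Q(x)$ be the distance to the $(d-2)$-faces of $Q$. Unfold $Q$ and its neighbour across the facet $F$ nearest to $x$. The inequality, applied in both simplices, shows that the ball of radius $c\rho_Q(x)$ about $x$ meets no facet other than $F$. Hence $\rho\asymp\rho_Q$ on $Q$, and
$$|\{\rho\le a\}|\lesssim a^2,\qquad\int_M\rho^{-3/2}<\infty,\qquad\int_{\partial X}\rho^{-1/2}<\infty.\tag{1}$$
We can also fix $c_0\in(0,1/100)$ such that $\ell:=c_0\rho\le1$ and each $B(x,10\ell(x))$ is a Euclidean ball meeting at most one facet.

Let $U$ be the set of points with normal coordinates $(p,s)$, where $p\in\partial X\setminus\Sigma$ and $|s|<\ell(p)/2$. These are Euclidean coordinates on $U$, and
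$$b=|s|<\ell\ \text{ on }U,\qquad b\ge\ell/4\ \text{ off }U.\tag{2}$$

**Geodesics.** For a unit tangent vector $z=(y,\theta)$, let $x_z(t)$ be its maximal geodesic in $M^\circ$. Let $Z_y\subset T_yM$ be the closed nonempty set where $\exp_y$ is undefined. Off $Z_y$, the map $\exp_y$ is a local isometry. We have
$$\min_{[0,t]}\rho\circ x_z\ \le\ \operatorname{dist}(t\theta,Z_y)\ \le\ \rho(x_z(t)).\tag{3}$$

To see this, note that $\rho(x)$ is the radius of the largest open ball about $0$ on which $\exp_x$ is defined. If $\rho\circ x_z\ge a$ on $[0,t]$, the exponential maps along the geodesic patch to a local isometry on the convex $a$-neighbourhood of $[0,t]\theta$. This local isometry is $\exp_y$, which gives the first inequality. If $\exp_y$ is defined on $B(t\theta,a)$, every geodesic from $x_z(t)$ exists for all times less than $a$. This gives the second.

**Operators.** Let $P\ge0$ be the square root of the Laplacian of $M$, and let $\Pi=(1+\kappa R)/2$. The restriction of $P^2$ to the range of $\Pi$ is equivalent to our Laplacian on $X$. Let $u_j$ be an orthonormal eigenbasis of this range, and put
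$$\nu_x=\sum_j|u_j(x)|^2\delta_{\lambda_j}.$$

The form on $M$ is Markovian. It satisfies the Nash inequality $\|u\|_2^{1+2/d}\lesssim\|u\|_{H^1}\|u\|_1^{2/d}$, because each simplex does. Therefore $\|e^{-sP^2}\|_{L^2\to L^\infty}\lesssim s^{-d/4}$ for $s\le1$ [Da, §2.4], and so
$$\nu_x([0,\mu])\lesssim(1+\mu)^d\qquad(x\in M^\circ).\tag{4}$$

Identify $B(y,10\ell(y))$ with a ball about $0$ in $\mathbb R^d$. If $b(y)<2\ell(y)$, then $\partial X$ is a hyperplane in this ball. Let $R_y$ be the reflection in it, and set $\Pi_y=(1+\kappa R_y)/2$ on $L^2(\mathbb R^d)$. If $b(y)\ge2\ell(y)$, set $\Pi_y=1/2$. In both cases $0\le\Pi_y\le1$, and $\Pi_y$ commutes with $|D|$, where $D=-i\nabla$.

Since $C_c^\infty(M^\circ)\subset\operatorname{Dom}P^2$, Euclidean finite propagation speed and uniqueness for the wave equation give
$$\langle\cos(tP)\varphi,\Pi\varphi'\rangle=\langle\cos(t|D|)\varphi,\Pi_y\varphi'\rangle\tag{5}$$
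for $|t|\le\ell(y)$ and $\varphi,\varphi'\in C_c^\infty(B(y,\ell(y)))$.

Write $K_f(|x|)=(2\pi)^{-d}\int e^{ix\cdot\xi}f(|\xi|)\,d\xi$, and define
$$\nu^0_x(f)=\tfrac12\big(K_f(0)+\kappa1_{b(x)<2\ell(x)}K_f(2b(x))\big).$$
This is a positive measure on $[0,\infty)$ with density $O(\mu^{d-1})$. By (5),
$$\nu_x(f)=\nu_x^0(f)\quad\text{if $f$ is even and }\hat f\in C_c^\infty(-\ell(x),\ell(x)).\tag{6}$$

## 3. Decomposition of the trace

Fix $1\le T\le T_*$, and let $g$ be either $g_T$ or $g_\infty$.

### A Tauberian inequality

Put $q(\mu)=\int_{|s|\ge|\mu|}|\eta(s)|\,ds$. Choose an even Schwartz function $h\ge q$ with $\hat h\in C_c^\infty(-1,1)$. For example, convolve $\sup_{|s|\le1}q(\cdot+s)$ with a suitable nonnegative band-limited function. Set
$$h_\tau(\mu)=h(\tau(\mu-\lambda))+h(\tau(\mu+\lambda)).$$
Then $|g_S-g_\infty|\le h_\tau$ for all $S\ge\tau$. So $|g-g_\tau|\le2h_\tau$ when $0<\tau\le T$. Hence any two positive measures $\nu,\nu^0$ of polynomial growth satisfy
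$$|(\nu-\nu^0)(g)|\le|(\nu-\nu^0)(g_\tau)|+2|(\nu-\nu^0)(h_\tau)|+4\nu^0(h_\tau).\tag{7}$$

As a first consequence,
$$|(\nu_x-\nu_x^0)(g)|\lesssim\lambda^{d-1}/\ell(x).\tag{8}$$
For $\ell(x)\ge1/\lambda$ this follows from (6) and (7) with $\tau=\ell(x)$. For $\ell(x)<1/\lambda$ it follows from (4).

### The partition of unity

Put
$$n=\lceil L\rceil,\qquad r=A_2(TL/\lambda)^{1/2},\qquad H=A_1n/r.$$
The constant $A_1$ is fixed in Lemma 2, and $A_2$ is then taken large. For any prescribed small $c>0$ we may thus assume
$$TH^2/\lambda\le cn,\qquad H/\lambda<r/(4T),\qquad H\le\lambda^{3/4}.\tag{9}$$
Also $\lambda^{-1/2}\le r\lesssim\lambda^{-1/3}$.

We use a cutoff of Ehrenpreis type. Convolve $1_{B(0,r/2)}$ with $n$ copies of a standard radial mollifier of radius $r/(4n)$. Let $w$ be the result, normalized in $L^2$. It is smooth, radial and supported in $B(0,r)$. Before normalization it equals $1$ on $B(0,r/4)$. Letting each mollifier absorb at most one factor $|D|$ gives
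$$\||D|^jw\|_2\le2^{d/2}(C_dn/r)^j,\qquad0\le j\le n.\tag{10}$$

Let $Y=\{\ell\ge10r\}$, and let $SY$ be the set of unit vectors over $Y$, with Liouville measure $dz$. For $z=(y,\theta)\in SY$ and $k>0$, define in the Euclidean ball about $y$
$$w_y=w,\qquad\varphi_{z,k}(x)=e^{ik\theta\cdot x}w(x).$$
Define the positive measure
$$\nu_z(f)=(2\pi)^{-d}\int_0^\infty\langle f(P)\varphi_{z,k},\Pi\varphi_{z,k}\rangle\,k^{d-1}dk.$$
Define $\nu_z^0$ in the same way, with $|D|$ and $\Pi_y$ in place of $P$ and $\Pi$.

The function $\chi(x)=\int_Yw_y(x)^2dy$ satisfies $0\le\chi\le1$, and $\chi=1$ where $\ell\ge11r$. Plancherel's theorem, applied to $w_yu_j$, gives the exact decomposition
$$\sum_jg(\lambda_j)=\int_M(1-\chi(x))\,\nu_x(g)\,dx+\int_{SY}\nu_z(g)\,dz.$$
Let $N^0(g)$ be the right side with $\nu_x^0,\nu_z^0$ in place of $\nu_x,\nu_z$.

**Lemma 1.** $N^0(g)=W(\lambda)+O(\lambda^{d-3/2})$.

*Proof.* By Plancherel, $\int\nu^0_{(y,\theta)}(f)\,d\theta=\operatorname{Tr}\big(wf(|D|)\Pi_yw\big)$. Therefore
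$$N^0(f)=|X|K_f(0)+\frac\kappa2\int_M\vartheta(x)K_f(2b(x))\,dx,$$
where
$$\vartheta(x)=(1-\chi(x))1_{b(x)<2\ell(x)}+\int_Yw_y(x)^21_{b(y)<2\ell(y)}\,dy.$$
We have $0\le\vartheta\le1$. Also $\vartheta=1$ wherever $b<\ell$, and in particular on $U$.

Take $f=1_{[-\mu,\mu]}$ with $\mu>0$. The usual Bessel function bound gives $|K_f(s)|\lesssim\mu^{d-3/2}s^{-3/2}$, since $d\ge2$. By (1) and (2), the integral over $M\setminus U$ is $O(\mu^{d-3/2})$.

In the integral over $U$, extend the range of $s$ to $\mathbb R$. This costs $O(\mu^{d-3/2}\int_{\partial X}\rho^{-1/2})$. Since
$$\int_{\mathbb R}K_f(2|s|)\,ds=\tfrac12(2\pi)^{1-d}\omega_{d-1}\mu^{d-1},$$
we obtain $N^0(f)=W(\mu)+O(\mu^{d-3/2})$, uniformly in $\mu>0$ and $r$.

This proves the lemma for $g_\infty$. For $g_T$, use
$$g_T=\int\eta_T(\lambda-\mu)\operatorname{sgn}(\mu)\,1_{[-|\mu|,|\mu|]}\,d\mu,$$
together with the fact that $\eta$ has integral $1$ and vanishing higher moments. ∎

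By (1), $\int_{\ell\le11r}\ell^{-1}\lesssim r$. Thus (8) and Lemma 1 yield
$$\sum_jg(\lambda_j)-W(\lambda)=\int_{SY}(\nu_z-\nu_z^0)(g)\,dz+O(\lambda^{d-1}r).\tag{11}$$

## 4. Following one piece

**Lemma 2.** Let $|\theta|=1$, $\lambda/2\le k\le2\lambda$, and $\varphi=e^{ik\theta\cdot x}w$ on $\mathbb R^d$. There is a smooth function $\Psi(t,x)$, $|t|\le T$, with $\Psi(0)=\varphi$ and $\operatorname{supp}\Psi(t)\subset B(t\theta,r)$, such that
$$\|\Psi(t)-e^{-it|D|}\varphi\|_2+\|(\partial_t^2+|D|^2)\Psi(t)\|_2+\|1_{|D-k\theta|>H}\Psi(t)\|_2\lesssim\lambda^{-10d}.$$

*Proof.* Let $\psi(\zeta)=|k\theta+\zeta|-k-\theta\cdot\zeta$. Then
$$e^{-it|D|}\varphi(x)=e^{ik(\theta\cdot x-t)}\big(e^{-it\psi(D)}w\big)(x-t\theta).$$
Define $\Psi$ by replacing $e^{-it\psi(\zeta)}$ with its Taylor polynomial $p_t(\zeta)$ of degree $n-3$ at $\zeta=0$. Since $p_t(D)$ is a differential operator and $p_0=1$, the support and the initial value are as claimed.

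On the complex ball $|\zeta|\le H$, the function $\psi$ is holomorphic and $O(H^2/\lambda)$. By (9), $|\partial_t^je^{-it\psi}|\le\lambda^2e^n$ there, for $j\le2$. For real $\zeta$ we also have $|\partial_t^je^{-it\psi}|\le(2|\zeta|)^j$. Cauchy's estimates give
$$|\partial_t^j(e^{-it\psi}-p_t)(\zeta)|\lesssim\lambda^2e^n(2|\zeta|/H)^{n-2},\qquad\zeta\in\mathbb R^d,\ j\le2.$$
Here one sums the Taylor tail for $|\zeta|\le H/2$, and bounds the two terms separately for $|\zeta|\ge H/2$.

By (10), the difference $\Psi-e^{-it|D|}\varphi$ and its $(t,x)$-derivatives of order at most two have $L^2$ norms
$$O\big(\lambda^4e^n(2C_d/A_1)^{n-2}\big).$$
This is $O(\lambda^{-10d})$ once $A_1$ is large in terms of $d$, which bounds the first two terms. For the third, the Fourier transform of the exact solution has modulus $|\hat w(\xi-k\theta)|$, and $\|1_{|D|>H}w\|_2\lesssim(C_d/A_1)^n$. ∎

**The stopping time.** Let $z=(y,\theta)\in SY$. Call $s\in\mathbb R$ a *return* if, for $(y',\theta')$ equal to $z$ or to $Rz$,
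$$\operatorname{dist}(x_z(s),y')\le2r,\qquad|\dot x_z(s)-\theta'|\le r/T.$$
The directions are compared in the Euclidean ball about $y'$.

Let $\tau(z)$ be the minimum of $T$ and of all $|s|\ge\ell(y)$ such that $s$ is a return or $\ell(x_z(s))\le r$. Then
$$10r\le\ell(y)\le\tau(z)\le T,$$
and $x_z$ exists and satisfies $\ell\circ x_z\ge r$ on $[-\tau(z),\tau(z)]$.

**Lemma 3.** For $\lambda/2\le k\le2\lambda$, $\varphi=\varphi_{z,k}$ and $|t|\le\tau(z)$,
$$\langle\cos(tP)\varphi,\Pi\varphi\rangle-\langle\cos(t|D|)\varphi,\Pi_y\varphi\rangle=O(\lambda^{-9d}).$$

*Proof.* For $|t|\le\ell(y)$ use (5). For $\ell(y)<|t|<\tau(z)$ we show that both terms are $O(\lambda^{-9d})$. The endpoint then follows by continuity.

Transplant $\Psi(t)$ to $M$ by the isometry $\exp_y:B(t\theta,r)\to B(x_z(t),r)$, and call the result $V(t)$. It is smooth and compactly supported in $M^\circ$, and $\|(\partial_t^2+P^2)V\|_2\lesssim\lambda^{-10d}$. The function $\frac12(V(t)+V(-t))$ has Cauchy data $(\varphi,0)$. By Duhamel's formula it differs from $\cos(tP)\varphi$ by $O(T^2\lambda^{-10d})$ in $L^2$.

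Since $R\varphi_{z,k}=\varphi_{Rz,k}$, we must bound $\langle V(s),\varphi_{z',k}\rangle$ for $s=\pm t$ and $z'=(y',\theta')\in\{z,Rz\}$. Suppose the supports meet. Then both lie in the Euclidean ball about $y'$. As $s$ is not a return, $|\dot x_z(s)-\theta'|>r/T$.

Up to $O(\lambda^{-10d})$ in $L^2$, the two Fourier transforms are supported in the balls of radius $H$ about $k\dot x_z(s)$ and $k\theta'$. These balls are disjoint by (9). So the first term is $O(\lambda^{-9d})$.

In the model, $\Psi(s)$ and $\varphi$ have disjoint supports because $|s|\ge10r$. If the supports of $\Psi(s)$ and $R_y\varphi$ meet, the component of $\theta$ parallel to the mirror has length at most $2r/|s|\le1/5$. Then $\theta$ differs from its reflection by more than $1$, and frequency separation applies again. ∎

**Proposition 4.** For $z\in SY$,
$$|(\nu_z-\nu_z^0)(g)|\lesssim\lambda^{d-1}/\tau(z).$$
If $g=g_T$ and $\tau(z)=T$, the left side is $O(1)$.

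*Proof.* We first discard the frequencies $k\notin[\lambda/2,2\lambda]$. For each fixed $m$, (9) and (10) give
$$\|(P^2-k^2)^m\varphi_{z,k}\|_2=\|(2k\theta\cdot D+|D|^2)^mw\|_2\lesssim(k+\lambda)^{7m/4}.$$
The same bound holds for $|D|$.

For fixed $k$, consider the two spectral measures in the definitions of $\nu_z$ and $\nu_z^0$. They have equal total mass, at most $1$, by (5) at $t=0$. By Chebyshev's inequality, each has mass $O((k+\lambda)^{-m/2})$ outside
$$\{\mu:|\mu^2-k^2|\le(k+\lambda)^2/100\}.$$
On this set, up to $O((k+\lambda)^{-m})$, the function $g$ equals $1$ if $k<\lambda/2$ and $0$ if $k>2\lambda$. Taking $m=2d+2$, we see that these $k$ contribute $O(1)$ to the difference.

Let $\nu,\nu^0$ be the parts of $\nu_z,\nu_z^0$ with $k\in[\lambda/2,2\lambda]$. Apply (7) with $\tau=\tau(z)$. The transforms $\hat g_\tau$ and $\hat h_\tau$ are supported in $[-\tau,\tau]$ and have $L^1$ norms $O(\lambda T)$. By Lemma 3, the first two terms on the right of (7) are $O(1)$. This already proves the last assertion.

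For the remaining term,
$$\nu^0(h_\tau)\lesssim\lambda^{d-1}\int|\hat w(\zeta)|^2\int_{\lambda/2}^{2\lambda}h_\tau(|k\theta+\zeta|)\,dk\,d\zeta.$$
The region $|\zeta|>H$ contributes $O(1)$. For $|\zeta|\le H$ we have $\partial_k|k\theta+\zeta|\ge1/2$, so the inner integral is $O(1/\tau)$. ∎

## 5. Few pieces stop early

**Lemma 5.** The set of unit vectors $z$ whose geodesic meets $\{\rho\le a\}$ during $[0,S]$ has measure $O(a(S+a))$.

*Proof.* By (1), the vectors based in $\{\rho\le2a\}$ have measure $O(a^2)$. Every other such geodesic spends time at least $a$ in $\{\rho\le2a\}$ during $[0,S]$. The flow is injective and measure preserving where it is defined. So the time spent there, integrated over $z$, is $O(Sa^2)$. Divide by $a$. ∎

The next lemma replaces any count of periodic orbits.

**Lemma 6.** Let $Z\subset\mathbb R^d$ be closed and nonempty, and put
$$G_1(v)=\min_{0\le t\le1}\operatorname{dist}(tv,Z),\qquad G_2(v)=\min_{4\le t\le5}\operatorname{dist}(tv,Z).$$
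Let $0<10\varepsilon\le\alpha\le CS$, and let
$$E=\{v:\ |v|\le4S,\ \ \alpha\le G_1(v)\le2\alpha,\ \ |G_1(v)-G_2(v)|\le\varepsilon\}.$$
Then
$$|E|\lesssim\frac\varepsilon\alpha\,\big|\{v:|v|\le5S,\ G_1(v)\le6\alpha\}\big|,$$
with a constant depending only on $d$ and $C$.

*Proof.* Each $G_i$ is $5$-Lipschitz. The function $F_i=G_i^2$ is a minimum of the quadratics $|tv-p|^2$ with $p\in Z$ and $0\le t\le5$. So $F_i-25|v|^2$ is concave, and
$$-\int\nabla\phi\cdot\nabla F_i\le50d\int\phi\tag{12}$$
for every compactly supported Lipschitz function $\phi\ge0$.

At a point of differentiability, $\nabla F_i=2t(tv-p)$ for a minimizing pair $(t,p)$. Thus, almost everywhere,
$$|\nabla F_1|\le2G_1,\qquad8G_2\le|\nabla F_2|\le10G_2.$$
Put $F=F_2-F_1$ and $\beta=5\varepsilon\alpha$. Almost everywhere on $E$ we have $|F|<\beta$ and $|\nabla F|\ge5\alpha$.

Choose a Lipschitz cutoff $0\le\Theta\le1$, as a product of functions of $|v|/S$ and $(G_1+G_2)/\alpha$, with these properties:

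- $\Theta=1$ where $|v|\le4S$ and $G_1+G_2\le5\alpha$, and in particular on $E$;
- $\Theta$ is supported where $|v|\le5S$ and $G_1+G_2\le6\alpha$;
- $|\nabla\Theta|\lesssim1/\alpha$.

Let $\tilde F=\max(-\beta,\min(F,\beta))$. Apply (12) to $F_2$ with $\phi=\Theta(\beta-\tilde F)$, and to $F_1$ with $\phi=\Theta(\beta+\tilde F)$. Adding the two inequalities gives
$$\int_{|F|<\beta}\Theta|\nabla F|^2\lesssim\beta\int\Big(\Theta+|\nabla\Theta|\big(|\nabla F_1|+|\nabla F_2|\big)\Big)\lesssim\beta\,|\operatorname{supp}\Theta|.$$
The left side is at least $25\alpha^2|E|$. ∎

**Proposition 7.** $\displaystyle\int_{\{\tau<T\}}\frac{dz}{\tau(z)}\lesssim rL^2.$

*Proof.* There are $O(L)$ dyadic scales $S\in[r,T]$. It therefore suffices to show that
$$\big|\{z\in SY:\ S\le\tau(z)<2S,\ \tau(z)<T\}\big|\lesssim SrL.$$
By the symmetry $\theta\mapsto-\theta$, we need only count those $z$ that stop at a positive time $s\in[S,2S)$.

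Let $K=\max(10^4,1/c_0)$. Discard all $z$ whose geodesic meets $\{\rho\le Kr\}$ during $[0,22S]$. By Lemma 5 they have measure $O(Sr)$. For every remaining $z=(y,\theta)$, the time $s$ is a return to some $z'=(y',\theta')\in\{z,Rz\}$.

*Step 1: the distance to $\Sigma$ is almost periodic.* We have $\rho\circ x_{z'}=\rho\circ x_z$. By (3), $\exp_{y'}$ is defined on the convex $Kr$-neighbourhood of $[0,20S]\theta'$, and it is $1$-Lipschitz there. The return condition gives, for $0\le t\le20S$,
$$x_z(s+t)=\exp_{y'}(v_0+t\theta''),\qquad|v_0|\le2r,\quad|\theta''-\theta'|\le r/T.$$
Since $S\le T$, it follows that
$$|\rho(x_z(t+s))-\rho(x_z(t))|\le22r,\qquad0\le t\le20S.$$

Let $a$ be the minimum of $\rho\circ x_z$ on $[0,20S]$. Shift a minimizing time by at most $20$ multiples of $s$. We find that every subinterval of $[0,20S]$ of length at least $2S$ contains a time at which $\rho\circ x_z\le a+440r$.

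*Step 2: apply Lemma 6.* Take $Z=Z_y$ and $\varepsilon=440r$. By (3) and Step 1,
$$G_1(v),\,G_2(v)\in[a,a+\varepsilon]\qquad\text{for all }v\in[2S,4S]\theta.$$
Moreover
$$Kr<G_1(v)\le\rho(y)\lesssim\min(S,1),$$
because $\ell(y)\le\tau(z)<2S$. So all these vectors $v$ lie in the sets $E$ of Lemma 6, for $O(L)$ dyadic values of $\alpha$ with $10\varepsilon\le\alpha\lesssim\min(S,1)$.

If $0<|v|\le5S$ and $G_1(v)\le6\alpha$, then by (3) the geodesic from $y$ in the direction of $v$ meets $\{\rho\le6\alpha\}$ during $[0,5S]$. Now pass to polar coordinates in Lemma 6, divide by $S^d$, and integrate over $y$. By Lemma 5, the remaining $z$ have measure
$$\lesssim\sum_\alpha\frac r\alpha\,\alpha(S+\alpha)\lesssim SrL.\qquad∎$$

## 6. Proofs of Theorems C and A

Take $g=g_T$. By (11) and Propositions 4 and 7,
$$\sum_jg_T(\lambda_j)-W(\lambda)=O(\lambda^{d-1}rL^2)=O\big(\lambda^{d-3/2}T^{1/2}L^{5/2}\big).$$
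This is Theorem C.

Take $g=g_\infty$. The pieces with $\tau=T$ now contribute $O(\lambda^{d-1}/T)$, so
$$|N(\lambda)-W(\lambda)|\lesssim\lambda^{d-3/2}T^{1/2}L^{5/2}+\lambda^{d-1}/T.$$
At $T=T_*$ both terms equal $\lambda^{d-4/3}L^{5/3}$. This is Theorem A. ∎

## 7. Proof of Theorem B

Let $d=2$. We need the short-time wave trace. For polygons it goes back to [Fe]; we include a proof.

**Lemma 8.** There is $t_0>0$ such that, for even $f$ with $\hat f\in C_c^\infty(-t_0,t_0)$,
$$\mathcal D(f):=\sum_jf(\lambda_j)-\int_0^\infty f\,dW=C_Xf(0).$$

*Proof.* The formulas in the proof of Lemma 1 give
$$\mathcal D(f)=\int_M\Big(\nu_x(f)-\tfrac12K_f(0)-\tfrac\kappa21_UK_f(2b)\Big)dx-\frac\kappa2\int_{\partial X}\int_{|s|\ge\ell(p)/2}K_f(2|s|)\,ds\,dp.$$
The function $K_f$ vanishes on $[t_0,\infty)$. By (2) and (6), only points $x$ and $p$ with $\ell<2t_0$ contribute.

For small $t_0$ these points lie well inside disjoint conical neighbourhoods of the vertices. By finite propagation speed, the integrands can be computed on the corresponding infinite cones. There $R$ commutes with dilations, $U$ and $\partial X$ are dilation invariant, and $\ell$ and $b|_U$ are homogeneous of degree one. Scaling therefore gives
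$$\mathcal D(f(\sigma\,\cdot))=\mathcal D(f),\qquad0<\sigma\le1.$$

Write $\mathcal D(f)=\langle u,\hat f\rangle$ with $u$ an even tempered distribution. Differentiating at $\sigma=1$ gives $tu'=0$ on $(-t_0,t_0)$. Since $u$ is even, it is constant there. Hence $\mathcal D(f)=Cf(0)$ for some constant $C$.

The Fourier transform of $e^{-s\mu^2}$ tends to zero rapidly away from the origin as $s\downarrow0$. So $\mathcal D(e^{-s\mu^2})\to C$, and $C=C_X$. ∎

Let $\mathcal E$ be the odd extension of $N-W-C_X$ from $(0,\infty)$. By Lemma 8, $\widehat{\mathcal E'}$ vanishes on $(-t_0,t_0)$. Since $\mathcal E$ is odd, $\hat{\mathcal E}$ vanishes there too.

With $m(s)=(1-s^2)_+^\gamma$ and $m_\lambda=m(\cdot/\lambda)$, integration by parts gives
$$\lambda^{-2\gamma}\mathcal R_\gamma(\lambda)=-\frac12\int m_\lambda'(\mu)\,\mathcal E(\mu)\,d\mu.\tag{13}$$

For large $\mu$, we estimate $\mathcal E*\eta_T(\mu)$ by Theorem C when $1\le T\le T_*(\mu)$, and by Theorem A when $T\ge T_*(\mu)$. For bounded $\mu$ it is uniformly bounded. Hence, for all $T\ge1$ and $\mu\in\mathbb R$,
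$$|\mathcal E*\eta_T(\mu)|\lesssim(1+|\mu|/\lambda)\,\min(\lambda T,\lambda^{4/3})^{1/2}L^{5/2}.\tag{14}$$

Decompose $\mathcal E=\sum\mathcal E_T$ over $T=1,2,4,\dots$, where
$$\mathcal E_1=\mathcal E*\eta_1,\qquad\mathcal E_T=\mathcal E*(\eta_T-\eta_{T/2})\quad(T\ge2).$$
The series converges almost everywhere, with locally bounded partial sums. Each $\mathcal E_T$ satisfies the bound (14). Its Fourier transform vanishes on $(-cT,cT)$, where $c=\min(t_0,1/4)$. So in $\int m_\lambda'\mathcal E_T$ we may replace $m_\lambda'$ by $m_\lambda'-m_\lambda'*\eta_{cT}$.

For $\Lambda\ge1$ we have
$$\int|m'-m'*\eta_\Lambda|(s)\,(1+|s|)\,ds\lesssim\Lambda^{-\gamma}.\tag{15}$$
Indeed, split $m'$ into smooth bumps of width $2^{-j}$ and height $O(2^{-j(\gamma-1)})$, at distance about $2^{-j}$ from $\pm1$. Fix an integer $p>\gamma$. Because the higher moments of $\eta$ vanish, the $j$-th bumps contribute $O\big(2^{-j\gamma}\min(1,(2^j/\Lambda)^p)\big)$. Summing over $j$ gives (15).

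Combining (13) and (14) with (15) at $\Lambda=c\lambda T$, we obtain
$$|\mathcal R_\gamma(\lambda)|\lesssim\lambda^{2\gamma}L^{5/2}\sum_{T=1,2,4,\dots}(\lambda T)^{-\gamma}\min(\lambda T,\lambda^{4/3})^{1/2}.$$
For $\gamma>1/2$ the sum is $O(\lambda^{1/2-\gamma})$. For $0<\gamma\le1/2$ it is $O(\lambda^{2/3-4\gamma/3}L)$. This proves Theorem B. ∎
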